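# Hurwitz–Brill–Noether theory over an arbitrary base curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over ℂ.

### Previous results

Let $C\to\mathbb P^1$ be a general cover of degree $k$ and genus $g$. Cook-Powell and Jensen [CJ, Theorems 1.1 and 1.3] showed that each maximal splitting type $\mu_\alpha$ with $|\mu_\alpha|\le g$ gives a component of $W^r_d(C)$ of dimension $g-|\mu_\alpha|$.

H. Larson [L] proved that all splitting loci are smooth of the expected dimension (see also [CJ2]). Larson, Larson and Vogt [LLV] proved that their closures are normal and Cohen–Macaulay, and irreducible when of positive dimension. Versions with totally ramified marked points are in [P, Ag, BH].

All of this concerns covers of $\mathbb P^1$. For covers $f$ of arbitrary degree of a curve of positive genus, the results on $f_*L$ known to me treat only trivial or general $L$ [BNR, DP, CLV]. We extend the theorems of Cook-Powell–Jensen and Larson to every base curve and all line bundles $L$.

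### New results

Fix a smooth connected projective curve $B$ of genus $h$, and integers $k\ge2$, $g\geq 0$, $d$ with $b:=2g-2-k(2h-2)>0$. Let $\mathcal H$ be the Hurwitz space of simply branched covers $f:C\to B$ of degree $k$ and genus $g$ with monodromy $S_k$. It is smooth of dimension $b$, and irreducible [GK, Theorem 9.2].

Let $\mathcal P\to\mathcal H$ be the relative Picard stack of degree $d$. Let $\mathrm{Bun}$ be the smooth stack of bundles on $B$ of rank $k$ and degree $e=d-b/2$. Define
$$\Phi:\mathcal P\to \mathrm{Bun},\qquad (f,L)\mapsto f_*L .$$
For $Z\subset\mathrm{Bun}$, put
$$W^Z(f)=\{L\in \mathrm{Pic}^d(C): f_*L\in Z\},\qquad JZ=\{E\otimes M:E\in Z,\ M\in \mathrm{Pic}^0(B)\}.$$
If $Z$ is closed and irreducible, so is $JZ$. Finally, let $\mathcal B^r=\{E:h^0(E)\ge r+1\}\subset \mathrm{Bun}$.

**Theorem A.** *Let $B$ be any curve of genus $h$, and let $g\ge 4k^3h$.*

1. *For all $f$ in a dense open subset of $\mathcal H$ and for every $L$, the map $\Phi$ is smooth at $(f,L)$.*
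2. *Let $Z\subset\mathrm{Bun}$ be an integral closed substack. For general $f$, the scheme $W^Z(f)$ is nonempty if and only if $\operatorname{codim}JZ\le g-h$. It is then reduced of pure dimension $g-\operatorname{codim}Z$, and it is smooth over the smooth locus of $Z$.*
3. *For general $f$, the irreducible components of $W^r_d(C)$ are exactly the components of the loci $W^Z(f)$, where $Z$ runs over the components of $\mathcal B^r$.*
4. *Consider a Harder–Narasimhan type occurring in $\mathrm{Bun}$, with ranks $r_i$, degrees $d_i$ and decreasing slopes. Put*
$$u=\sum_{i<j}\big(d_ir_j-d_jr_i+r_ir_j(h-1)\big).$$
*For general $f$, the locus of $L$ such that $f_*L$ has this type is nonempty if and only if $u\le g-h$. It is then smooth of pure dimension $g-u$.*

For $h=0$ there is no restriction on $g$, and the components of $\mathcal B^r$ are the closures of the bundles $\mathcal O(\mu_\alpha)$ [CJ, §2.2]. So the case $h=0$ contains the main theorem of [CJ] and the dimension and smoothness theorem of [L].

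Over an elliptic curve we obtain an explicit answer in every genus.

**Theorem B.** *Let $B$ be an elliptic curve and $g\ge2$. Assume that $B$ is general or that $g\ge4k^3$. Let $f\in\mathcal H$ be general. Suppose $m_0=r+1$ and $m_1=g-d+r$ are positive, and put $\rho=g-m_0m_1$. The dimensions of the irreducible components of $W^r_d(C)$ are exactly the following numbers.*

* *The numbers*
$$\rho+(m_0-s)(m_1-s)-(m_0-s)\beta-(m_1-s)\alpha$$
*that are nonnegative (positive if $s=0$), where the integers $s,\alpha,\beta$ satisfy*
$$0\le s<\min(m_0,m_1),\quad \alpha,\beta\ge1,\quad s+\alpha+\beta=k,\quad \frac{\alpha}{m_0-s}+\frac{\beta}{m_1-s}\le1. \tag{1}$$
* *The number $\rho$, if $\rho\ge0$ and either $\min(m_0,m_1)<k$ or $m_0=m_1=k$.*

*The conclusion of Theorem A(4) also holds.*

Some bound on $g$ is needed in A(1): smoothness forces $b+g>k^2(h-1)$, so $g>k^2(h-1)/3$ when $h\geq1$. We do not claim that $4k^3h$ is optimal. We also do not prove an analogue of the irreducibility theorem of [LLV].

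### Method

A failure of smoothness of $\Phi$ gives a Higgs field with zero diagonal. Moving the branch points imposes a further vanishing, in the spirit of Arbarello–Cornalba [AC]. We specialize to covers with sheets glued together, as is done for Tschirnhausen bundles in [DP]. The key point is Lemma 3: when the gluing follows a cyclic order of the sheets, the Higgs field moves in a one-parameter family with holomorphic determinant. The existence proof adapts Larson's idea [L] that a universal class does not depend on $g$.

## 2. Admissible Higgs fields

A *nodal cover* $X\to B$ is obtained from a smooth connected degree $k$ cover $f_1:C_1\to B$ by gluing a pair of points in each of $n$ distinct unramified fibres. We require that $X$ have arithmetic genus $g$. We also require that the monodromy of $f_1$ and the transpositions of the glued pairs generate $S_k$.

Let $f:X\to B$ be a nodal cover or a member of $\mathcal H$. Let $F$ be a rank one torsion-free sheaf on $X$, and put $E=f_*F$. A *Higgs field* is a section $\phi\in H^0(\mathcal End\,E\otimes K_B)$. Where $f$ is étale, it is locally a matrix $(\phi_{ij})$ indexed by the sheets.

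At a point of $X$ of local degree two, the completed local ring is $\widehat{\mathcal O}_B[w]/(w^2-\delta)$. The completed stalk of $F$ is a rank two summand $E'$ of $\widehat E$. Let $\phi'$ be the corresponding diagonal block of $\phi$. We call $\phi$ *admissible* if:

* **(A1)** all diagonal entries $\phi_{ii}$ vanish;
* **(A2)** at each point of local degree two, $w^{-1}\phi'$ maps $E'$ into $E'\otimes K_B$.

By Serre duality, the Higgs fields form the cotangent space to $\mathrm{Bun}$ at $E$.

**Lemma 1.** *A Higgs field annihilating the image of $d\Phi$ at $(f,L)$ is admissible.*

*Proof.* Regluing $E$ on a punctured formal disc by $1+\epsilon\xi$, with $\epsilon^2=0$, gives a tangent vector. Its pairing with $\phi$ is $\operatorname{Res}\operatorname{tr}(\xi\phi)$. Diagonal matrices $\xi$ come from deformations of $L$, and this gives (A1).

At a ramification point write $w^2=x$ and use the basis $1,w$. By (A1), $\operatorname{tr}\phi'=\operatorname{tr}w\phi'=0$. So
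$$w=\begin{pmatrix}0&x\\1&0\end{pmatrix},\qquad \phi'=\begin{pmatrix}a&-xc\\c&-a\end{pmatrix}dx,\qquad w^{-1}\phi'=\begin{pmatrix}c&-a\\a/x&-c\end{pmatrix}dx .$$
Moving the branch point replaces $x$ by $x-\epsilon$ in the first matrix, giving a matrix $w_\epsilon$. The matrix $\gamma=\operatorname{diag}(1,1-\epsilon/2x)$ satisfies $\gamma w_\epsilon\gamma^{-1}=(1-\epsilon/2x)w$. Hence regluing by $\gamma$ comes from a deformation of $(f,L)$. Its pairing with $\phi$ is $\pm a(0)/2$, so $a(0)=0$. This is (A2). ∎

**Lemma 2.** *Suppose the general $f\in\mathcal H$ has a degree $d$ line bundle with a nonzero admissible Higgs field. Then every nodal cover has a rank one torsion-free sheaf of degree $d$ with such a field.*

*Proof.* We first show that admissible fields specialize. Take a finite flat family of covers over $S=\mathbb C[[\tau]]$. Assume its generic fibre is in $\mathcal H$ and carries $(L,\phi)$, and that its special fibre is in $\mathcal H$ or is a nodal cover.

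Extend $L$ to a coherent sheaf, push it forward, and take the double dual. The result is a vector bundle on the regular surface $B_S$, and it is still a module over the algebra of the cover. Its special fibre is therefore $f_*F$, with $F$ torsion-free of rank one and degree $d$.

Scale $\phi$ by a power of $\tau$ so that it extends with nonzero reduction. Condition (A1) persists. Near a point of local degree two, the family is $w^2=\delta$ with $\tau\nmid\delta$. By (A2) on the generic fibre, $w^{-1}\phi'$ is regular in codimension one, hence regular. So (A2) persists too.

The locus of covers in $\mathcal H$ carrying a nonzero admissible field is thus constructible and closed under specialization. By hypothesis it is all of $\mathcal H$.

Now smooth a nodal cover by perturbing its local equations: use $w^2=x^2-\tau$ at a node, and $x=z^l+\tau z$ at a ramification point of index $l$. After a general translation of the local branch points, the smoothing is simply branched with monodromy $S_k$. Apply the specialization argument after a finite base change. ∎

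Let $F$ be such a sheaf on a nodal cover, and let $L$ be its pullback to $C_1$ modulo torsion. Then $d-n\le\deg L\le d$. Consider a node over $x=0$ joining sheets $i$ and $j$, and trivialize $L$ and $K_B$ nearby. There are two cases.

The node is *split* if locally $E=f_{1*}L$. An admissible $\phi$ then has regular entries, and $\phi_{ij}(0)=\phi_{ji}(0)=0$.

Otherwise the node is *glued*: $E=\{\sigma:\sigma_i(0)=\lambda\sigma_j(0)\}$ for some $\lambda\in\mathbb C^*$. Here $E'$ has basis $(\lambda,1),(x,0)$, and $w=\operatorname{diag}(x,-x)$. So a matrix with zero diagonal is admissible at the node exactly when:

* **(a)** entries outside columns $i,j$ are regular, and $\phi_{il}(0)=\lambda\phi_{jl}(0)$ for $l\ne i,j$;
* **(b)** for $l\neq i,j$, the entries $\phi_{li},\phi_{lj}$ have at most simple poles, and $\lambda\phi_{li}+\phi_{lj}$ is regular;
* **(c)** $\phi_{ij}$ and $\phi_{ji}$ are regular and vanish at $0$;
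* **(d)** $\partial_x\phi_{ij}(0)=-\lambda^2\,\partial_x\phi_{ji}(0)$.

Conditions (a)–(c) already imply that the matrix preserves $E$.

Now suppose that $f_1$ is étale over an analytic open set $U\subset B$, with sheets locally indexed by $\mathbb Z/k$ up to translation. Suppose each node over $U$ joins consecutive sheets $j,j+1$. For $t\in\mathbb C^*$ define
$$(\phi_t)_{j,j+m}=t^m\phi_{j,j+m}\quad(1\le m\le k-1),\qquad (\phi_t)_{jj}=0.$$
Define $E_t$ by replacing each gluing condition $\sigma_j=\lambda\sigma_{j+1}$ with $\sigma_j=t\lambda\sigma_{j+1}$.

**Lemma 3.** *If $\phi$ is admissible, then $\phi_t$ preserves $E_t$. In particular $\det\phi_t$ is holomorphic on $U$.*

*Proof.* Let $l\ne j,j+1$. The exponent of $t$ in position $(j,l)$ is one more than in position $(j+1,l)$. The exponent in position $(l,j+1)$ is one more than in position $(l,j)$. So $\phi_t$ satisfies (a)–(c) with $t\lambda$ in place of $\lambda$. At split nodes there is nothing to check. ∎

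Up to sign, the coefficients of $t^k$ and $t^{k(k-1)}$ in $\det\phi_t$ are
$$\Pi_+=\prod_j\phi_{j,j+1},\qquad \Pi_-=\prod_j\phi_{j+1,j}.$$
These are therefore holomorphic too. Both vanish at every split node.

## 3. Proof of Theorem A(1)

The non-smooth locus of $\Phi$ has closed image in $\mathcal H$. Suppose this image is all of $\mathcal H$. By Lemma 1, every $f$ carries a nonzero admissible field.

If $k=2$, then $\det\phi=-\phi_{12}\phi_{21}$ is a nonzero quadratic differential on $B$. By (A2) it vanishes at all branch points. So $b\le4h-4$, that is, $g\le 4h-3$, a contradiction. From now on $k\ge3$.

### 3.1. A bounded family

Choose $f_1:C_1\to B$ with monodromy $(12),(23),\dots,(k-1,k)$ at $k-1$ points, the inverse of their product at a point $o$, and trivial monodromy on the handles. Then $C_1$ has genus $g_1=kh$, and $f_1$ is totally ramified over $o$. Put $n=g-g_1$.

Let $D$ be the normalization of the off-diagonal part of $C_1\times_BC_1$, with projections $p_1,p_2$. It is irreducible because the monodromy is $S_k$. A meromorphic Higgs field on $f_{1*}L$ with zero diagonal is the same as a meromorphic section of
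$$M_L=p_1^*L\otimes p_2^*(K_{C_1}\otimes L^{-1}),\qquad \deg M_L=\kappa:=(k-1)(2g_1-2).$$
The section is regular wherever the Higgs field is, since $(f_{1*}L)^\vee\otimes K_B=f_{1*}(K_{C_1}\otimes L^{-1})$.

Over a small disc $\Delta$ about $o$, the cover is $x=z^k$. Order the sheets as $\zeta^jz$, where $\zeta=e^{2\pi i/k}$. Trivialize $L$ and write
$$\phi_{j,j+m}=a_m(\zeta^jz)\,dx/x .$$
Over $\Delta$ we omit the factor $dx/x$. At the $m$-th point of $D$ above $o$, the section of $M_L$ has order $\operatorname{ord}_0a_m-1$.

Let $T$ be an effective divisor of degree $n$ on $\Delta\setminus\{o\}$, pulled back to $D$ when needed. Let $d-n\le \deg L\le d$. Call $\phi\in H^0(D,M_L(T))$ *tame* if $\det\phi_t$ is holomorphic on $\Delta$ for all $t$. Since all $a_m$ vanish at $0$, the functions $\det\phi_t$, $\Pi_+$ and $\Pi_-$ vanish at $o$. By Lemma 3, an admissible field on a nodal cover with nodes $z\sim\zeta z$ over $T$ is tame.

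We take limits as follows. If $T_\nu\to T$, then any nonzero sections of $M_{L_\nu}(T_\nu)$ converge to a nonzero section of some $M_L(T)$, after rescaling and passing to a subsequence. This holds because Picard varieties and symmetric powers of $D$ are compact. In local trivializations of a Poincaré bundle, the convergence is locally uniform away from $T$. By the maximum principle, expressions that are holomorphic across $T_\nu$ also converge across $T$.

**Lemma 4.** *There is a smaller disc $\Delta'\ni o$ with the following property. If $T$ is supported in $\Delta'\setminus\{o\}$ and $\phi\ne0$ is tame, then $\Pi_+\Pi_-$ has at most $\kappa+2$ zeros in $\Delta'$, counted with multiplicity.*

*Proof.* Otherwise there are counterexamples on discs shrinking to $o$. Let $\phi\in H^0(M_L(n\cdot o))$ be a nonzero limit of them. Then $\det\phi_t$ is holomorphic and vanishes at $o$.

Let $\ell=\min_m\operatorname{ord}_0a_m$, and let $c_m$ be the coefficient of $z^\ell$ in $a_m$. The coefficient of $x^\ell$ in $\det\phi_t$ is, up to sign, the circulant determinant
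$$\prod_{j}\Big(\sum_m c_mt^m\zeta^{jm}\Big).$$
This is a nonzero polynomial in $t$. Hence $\ell\ge1$, and $\phi$ is a regular section of $M_L$.

As $D$ is irreducible, $\phi$ has exactly $\kappa$ zeros. Therefore
$$\operatorname{ord}_o(\Pi_+\Pi_-)=\operatorname{ord}_0a_1+\operatorname{ord}_0a_{k-1}\le\kappa+2 .$$
Hurwitz's theorem on zeros of uniform limits now contradicts the choice of the counterexamples. ∎

If $h=0$, then $\kappa+2<0$, so there are no nonzero tame fields for such $T$. This contradicts Lemma 2 and finishes that case. Assume from now on that $h\ge1$.

Fix $T$ as in Lemma 4. Tameness is the vanishing of finitely many polar coefficients, so the pairs $(L,[\phi])$ with $\phi\neq0$ tame form an algebraic set $\mathcal T(T)$. By Lemma 4, each such $\phi$ satisfies $1\le\operatorname{ord}_0a_1\le\kappa+1$. For fixed $L$, the coefficients of $z,\dots,z^{\kappa+1}$ in $a_1$ are thus $\kappa+1$ linear forms with no common zero on the projective fibre of $\mathcal T(T)$. Hence
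$$\dim\mathcal T(T)\le g_1+\kappa. \tag{2}$$

### 3.2. Colliding nodes

Put $N=2\kappa+g_1+1$. Then $Nk\le n$, because
$$g_1+Nk=(4k^2-3k+1)g_1-4k^2+5k\le4k^3h\le g.$$
In $\Delta'\setminus\{o\}$ fix distinct points $\xi_1,\dots,\xi_N$ and $n-Nk$ further points. Let $T_0$ be $k\sum\xi_i$ plus the further points. Near each point, number the sheets in their cyclic order.

Choose vectors $y^{(1)},\dots,y^{(N)}\in\mathbb C^{\mathbb Z/k}$, each with distinct coordinates. For small $\varepsilon\neq0$, form a nodal cover by gluing sheets $j$ and $j+1$ over $\xi_i+\varepsilon y^{(i)}_j$ for all $i,j$, and sheets $0$ and $1$ over each further point.

By Lemma 2, this cover carries a nonzero admissible field $\phi^\varepsilon$. Along a sequence $\varepsilon\to0$ these converge to some $(L,[\phi])\in\mathcal T(T_0)$. Call $\xi_i$ *good* if $\Pi_+\Pi_-$, computed for $\phi$, does not vanish there. Since $\Pi_+\Pi_-$ vanishes at least doubly at $o$, Lemma 4 shows that at least $N-\kappa$ of the points $\xi_i$ are good.

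Let $A$ be a matrix with zero diagonal and all $A_{j,j\pm1}\neq0$. Say that a vector $y$ with distinct coordinates is *compatible* with $A$ if there are $t\in\mathbb C^*$ and an eigenvector $v\in(\mathbb C^*)^k$ of $A_t$ such that
$$\frac{v_j^2}{v_{j+1}^2}=t^2\,\frac{A_{j,j+1}}{A_{j+1,j}}\cdot\frac{y_j-y_{j-1}}{y_{j+1}-y_j}\qquad\text{for all }j. \tag{3}$$
This property is unchanged if $A$ is rescaled or conjugated by a diagonal matrix.

**Lemma 5.** *If $\xi=\xi_i$ is good, then $\phi$ is regular at $\xi$, and $y=y^{(i)}$ is compatible with $A=\phi(\xi)$.*

*Proof.* Put $x_j=\xi+\varepsilon y_j$. For small $\varepsilon$, the function $\Pi_+\Pi_-$ of $\phi^\varepsilon$ has no zero near $\xi$. So all $k$ nearby nodes are glued, with constants $\lambda_j$. By (a)–(c),
$$\phi^\varepsilon_{j,j+1}=\psi_j\,\frac{x-x_j}{x-x_{j+1}},\qquad \phi^\varepsilon_{j+1,j}=\chi_j\,\frac{x-x_j}{x-x_{j-1}},$$
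with $\psi_j,\chi_j$ holomorphic on a fixed disc about $\xi$.

These functions converge to $\phi_{j,j+1}$ and $\phi_{j+1,j}$, which are therefore holomorphic at $\xi$. Their values $A_{j,j+1}$ and $A_{j+1,j}$ at $\xi$ are nonzero, because $\xi$ is good. By (d),
$$\lambda_j^2\longrightarrow\frac{A_{j,j+1}}{A_{j+1,j}}\cdot\frac{y_j-y_{j-1}}{y_{j+1}-y_j}. \tag{4}$$
So we may assume that each $\lambda_j$ converges in $\mathbb C^*$.

Define a constant matrix $R_t$ by $(R_t\sigma)_j=\sigma_j-t\lambda_j\sigma_{j+1}$, and put $Q=\operatorname{diag}(x-x_j)$. Near $\xi$,
$$E_t=\{\sigma\in\mathcal O^k:R_t\sigma\in Q\,\mathcal O^k\}.$$
Fix a small $t\ne0$, so that $R_t$ and its limit are invertible. By Lemma 3, $Q^{-1}R_t\phi^\varepsilon_tR_t^{-1}Q$ is holomorphic. Since $Q$ tends to the scalar $x-\xi$, the limit $\phi_t$ is holomorphic at $\xi$. Hence so is $\phi$.

Next choose $t$ with $t^k\prod\lambda_j=1$, varying so that it converges as $\varepsilon\to0$. Define $v$ by $v_0=1$ and $v_j=t\lambda_jv_{j+1}$. Then $\ker R_t=\mathbb Cv$, also in the limit.

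The constant vector $v$ is a section of $E_t$. So $(R_t\phi^\varepsilon_tv)_j$ is holomorphic and vanishes at $x_j$. In the limit we get $R_tA_tv=0$. Thus $v$ is an eigenvector of $A_t$, and (4) gives (3). ∎

**Lemma 6.** *The vectors compatible with a fixed $A$ form a set of dimension at most $k-1$.*

*Proof.* Multiplying the equations (3) determines $t^{2k}$, so we may fix $t$. After rescaling $v$, equation (3) says that
$$y_j-y_{j-1}=c_jv_j^2,$$
with nonzero constants $c_j$ depending only on $A$ and $t$. Summing over $j$ shows that $v$ lies on the quadric $\sum c_jv_j^2=0$. This quadric is irreducible because $k\ge3$.

The matrix $A_t$ is not scalar, so its eigenvectors lie in finitely many hyperplanes. Hence $v$ varies in dimension at most $k-2$. Finally, $v$ determines $y$ up to adding a constant. ∎

We can now finish. For each $I\subset\{1,\dots,N\}$ of size $N-\kappa$, consider the constructible set of points
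$$\big((L,[\phi]),(y^{(i)})_i\big)\in\mathcal T(T_0)\times\mathbb C^{Nk}$$
such that, for all $i\in I$, the field $\phi$ is regular at $\xi_i$ and $y^{(i)}$ is compatible with $\phi(\xi_i)$. By (2) and Lemma 6, its dimension is at most
$$(g_1+\kappa)+Nk-(N-\kappa)=Nk-1 .$$
But by Lemma 5, the projections of these finitely many sets cover a dense open subset of $\mathbb C^{Nk}$. This contradiction proves Theorem A(1). ∎

## 4. Existence, and the rest of Theorem A

Let $g\ge 4k^3h$, and let $Z\subset\mathrm{Bun}$ be integral and closed. By A(1), over a dense open subset of $\mathcal H$, the preimage $\Phi^{-1}(Z)$ is reduced of pure codimension $\operatorname{codim}Z$, and smooth over the smooth locus of $Z$. In characteristic zero these properties pass to the general fibre $W^Z(f)$, if it is nonempty. This proves A(2) apart from the criterion for nonemptiness.

By the projection formula, $W^Z(f)\ne\emptyset$ if and only if $W^{JZ}(f)\neq\emptyset$. The latter locus is invariant under $f^*\mathrm{Pic}^0(B)$, so it has dimension at least $h$ when nonempty. This gives the necessity of the condition $\operatorname{codim}JZ\le g-h$. Sufficiency holds with no assumption on $g$ or $f$.

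**Proposition 7.** *For every $g$ and every $f\in\mathcal H$, if $\operatorname{codim}JZ\le g-h$ then $W^Z(f)\ne\emptyset$.*

*Proof.* We may assume $Z=JZ$. Put $u=\operatorname{codim}Z$. We keep $B,k,e$ fixed and let $g$ vary.

*Step 1: for infinitely many $g$, the locus $W^Z(f)$ is nonempty for general $f$.*

Fix $E\in Z$. Let $G$ be a line bundle of large degree on $B$, and let $\vartheta\in H^0(\mathcal End\,E\otimes G)$ be general. By Bertini's theorem, the discriminant of $\vartheta$ has simple zeros. So its spectral cover $f:C\to B$ is smooth and simply branched, and $E=f_*L$ for a line bundle $L$ [BNR, §3].

The monodromy is $S_k$. Indeed, some section has, at one point, the 1-jet of the companion matrix of $z^k-x$. For nearby general $\vartheta$, the local monodromy is transitive and generated by transpositions.

Let $v=h^0(\mathcal End\,E\otimes K_B)$, and let $v'$ bound the number of zeros of nonzero Higgs fields on $E$. We may assume that $H^0(\mathcal End\,E\otimes G)$ surjects onto the fibres at $v+v'$ fixed points. For each $\phi\ne0$, the equation $\operatorname{tr}(\phi\vartheta)=0$ then imposes at least $v$ conditions on $\vartheta$, while $[\phi]$ depends on $v-1$ parameters. So for general $\vartheta$, no nonzero $\phi$ satisfies (A1).

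By the proof of Lemma 1, deformations of $L$ alone then surject onto those of $E$. Hence $\mathcal P\to\mathcal H\times\mathrm{Bun}$ is smooth, and so open, near $(f,L)$. It follows that $E$ is the direct image of a line bundle on the general cover of this genus. The genus tends to infinity with $\deg G$.

*Step 2: a universal class.*

For any $g$ and $f$, let $P\subset\mathrm{Pic}^d(C)$ be a component of a fibre of $L\mapsto\det f_*L$. It is a translate of an abelian variety of dimension $g-h$, and the theta class $\theta$ is ample on it.

Let $\mathcal L$ be a Poincaré bundle on $C\times P$, normalized at a point of $C$. By [ACGH, VIII.2], $\operatorname{ch}\mathcal L=1+d\eta_C+\gamma-\eta_C\theta$. Here $\eta$ denotes a point class, and $\gamma\in H^1(C)\otimes H^1(P)$. Grothendieck–Riemann–Roch gives
$$\operatorname{ch}\big((f\times1)_*\mathcal L\big)=k+e\,\eta_B-\eta_B\theta .$$
The term in $H^1(B)\otimes H^1(P)$ vanishes because the determinant is constant on $P$.

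The ring $H^*(\mathrm{Bun},\mathbb Q)$ is generated by the Künneth components of the Chern classes of the universal bundle [AB, §2]. So the class $[Z]$ pulls back to $a\theta^u$ on $P$, where $a\in\mathbb Q$ is independent of $g$ and $f$.

Take $g\ge4k^3h$ as in Step 1, and take $f$ general. Then $W^Z(f)$ is nonempty of pure codimension $u$. The same holds for $W^Z(f)\cap P$ in $P$, because $\mathrm{Pic}^0(B)\times P\to\mathrm{Pic}^d(C)$ is étale and surjective and $Z=JZ$. Hence $a>0$.

For arbitrary $g$ and $f$ with $u\le g-h$, the class $a\theta^u$ is therefore nonzero on $P$. So $P$ meets $W^Z(f)$. ∎

This proves A(2).

For A(3), note that $W^r_d(C)=\bigcup_Z W^Z(f)$, and that only finitely many components $Z$ of $\mathcal B^r$ meet the image of $\Phi$. If $Z\ne Z'$ are two of them, then $Z\cap Z'$ has larger codimension than $Z$. By A(2), no component of $W^Z(f)$ lies in $W^{Z'}(f)$.

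For A(4), the Harder–Narasimhan stratum is smooth, irreducible and locally closed of codimension $u$ [AB], and it is invariant under $\mathrm{Pic}^0(B)$. Apply A(2) to its closure and to the components of its boundary. This completes the proof of Theorem A. ∎

## 5. Covers of elliptic curves

Let $h=1$ and trivialize $K_B$. We use Atiyah's classification [At]. In particular, indecomposable bundles are semistable, and $\operatorname{Hom}(V,V')\neq0$ whenever $V$ has smaller slope than $V'$.

### 5.1. Removing the bound on the genus

**Proposition 8.** *Let $g\geq2$, and let $B$ and $f\in\mathcal H$ be general. Let $\phi$ be admissible on $E=f_*L$. If $E$ is not semistable, or if $\phi$ factors through a trivial bundle, then $\phi=0$.*

*Proof.* Write $E=\bigoplus E_c$ for the generalized eigenbundles of $\phi$. Call eigenvalues $c,c'$ *linked* if, in one of the two orders, there is an endomorphism $\psi\ne0$ of $E$ with
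$$\phi\psi=c\psi,\qquad\psi\phi=c'\psi. \tag{5}$$
Such a $\psi$ exists exactly when $\operatorname{Hom}(E_{c'},E_c)\ne0$. Both hypotheses imply:

$(*)$ *any two nonzero eigenvalues are joined by a chain of linked eigenvalues.*

In the first case, $E$ has indecomposable summands of at least two slopes, and any two summands of different slopes admit a nonzero map in one direction. In the second case, each $E_c$ with $c\ne0$ is a summand of a trivial bundle, hence trivial.

Property $(*)$ survives the specializations in Lemma 2, since each $\psi$ can be rescaled to have nonzero reduction.

The set of $j$-invariants for which the proposition holds is constructible. So it suffices to prove it for $B=\mathbb C^*/q^{k\mathbb Z}$ for all small real $q>0$. Suppose it fails along a sequence $q\to0$.

Take $C_1=\mathbb C^*/q^{\mathbb Z}$, mapping to $B$ by $x=z^k$. Put $n=g-1$, and glue $z_i=q^{i/n}$ to $\zeta z_i$ for all $i\in \mathbb Z$. The resulting nodal cover carries a nonzero admissible $\phi$ satisfying $(*)$.

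*Passing to the limit.* Present $L$ on $\mathbb C^*$ by a monomial factor of automorphy. An endomorphism of $E$ is then an operator
$$\sigma(z)\mapsto\sum_{m=0}^{k-1}a_m(z)\,\sigma(\zeta^mz).$$
Its coefficients satisfy $|a_m(qz)|=|a_m(z)|$, and they are holomorphic except for at most simple poles where $z^k=z_i^k$. Normalize a nonzero endomorphism so that the maximum of all $|a_m|$ on
$$\{z:|(z/z_i)^k-1|\ge\tfrac12\text{ for all }i\}$$
equals $1$. By periodicity, this maximum is attained on the boundary.

By Montel's theorem we may assume that, for each $i$, the functions $(z^k-1)a_m(z_iz)$ converge locally uniformly on $\mathbb C^*$. The limits of $a_m(z_iz)$ are bounded near $0$ and $\infty$. So they are rational functions with poles only at $z^k=1$. For at least one $i$, the limit operator is nonzero.

We may also assume that the eigenvalues of $\phi$ converge. There are two cases.

* **(I)** All eigenvalues tend to $0$. Choose $i$ for which the limit of $\phi$ is nonzero. This limit is nilpotent.
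* **(II)** Otherwise, since $\operatorname{tr}\phi=0$, there are two distinct nonzero limit eigenvalues. By $(*)$, some linked pair has distinct limits $c\ne c'$. Choose $i$ for which the corresponding normalized $\psi$ has a nonzero limit. The limits satisfy (5).

From now on $\phi$ and $\psi$ denote the limits at this $i$, and $a_m$ denotes the coefficients of $\phi$. We may assume that the $i$-th node is always split, or that its gluing constant tends to some $\lambda\in\mathbb P^1$.

If the node is split, the limit operators have no poles, so their coefficients are constant. If $\lambda=0$ or $\infty$, the same is true after conjugating by $z-1$ or $z-\zeta$ respectively. Operators with constant coefficients form the commutative semisimple algebra $\mathbb C[\mathbb Z/k]$. This rules out both (I) and (II). So $\lambda\in\mathbb C^*$, and (a)–(c) hold in the limit.

*The one-node computation.* As in Lemma 3, $\phi_t$ preserves
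$$\Lambda_t=\{\sigma\in\mathbb C[z^{\pm1}]:\sigma(1)=t\lambda\,\sigma(\zeta)\}.$$
Its coefficients are regular at $0$ and $\infty$. So it neither lowers the lowest exponent of $\sigma$ nor raises the highest. The space $\Lambda_t\cap\langle z^j,z^{j+1}\rangle$ is spanned by
$$\sigma_j(t)=(1-t\lambda\zeta^{j+1})z^j-(1-t\lambda\zeta^j)z^{j+1}.$$
Comparing lowest coefficients for general $t$, and then using continuity, gives for all $t$
$$\phi_t\,\sigma_j(t)=c_j(t)\,\sigma_j(t),\qquad c_j(t)=\sum_ma_m(0)t^m\zeta^{jm}.$$

In case (I), all $c_j(1)$ vanish. So all $a_m(0)$ vanish, and hence all $c_j(t)$ vanish. For general $t$ the $\sigma_j(t)$ span $\Lambda_t$, so $\phi_t=0$. This is a contradiction.

In case (II), we have $[\phi,\psi]=(c-c')\psi$. Since constant-coefficient operators commute, the coefficients of $\psi$ vanish at $0$ and $\infty$. So $\psi$ strictly raises lowest exponents and strictly lowers highest ones. In particular it kills every $\sigma_j(1)$.

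The space $\Lambda_1$ is spanned by the $\sigma_j(1)$ together with the elements $\pi_j=z^{j-1}+\zeta^{-1}z^{j+1}$ for those $j$ with $\lambda\zeta^j=1$. Thus, for one such $j$, the element $\psi\pi_j$ is a nonzero multiple of $z^j$.

For this $j$, the element $\sigma_{j-1}(1)$ is also a nonzero multiple of $z^j$. Hence $\psi z^j=0$ and $\phi z^j=c_{j-1}(1)z^j$, which gives $c=c_{j-1}(1)$. On the other hand, $\phi\pi_j\equiv c_{j-1}(1)\pi_j$ modulo $\mathbb Cz^j$. Applying $\psi$ gives $c'=c_{j-1}(1)$. So $c=c'$, a contradiction. ∎

### 5.2. The components of $\mathcal B^r$

Here $e=m_0-m_1$. Let $s,\alpha,\beta$ satisfy the conditions of (1) other than the last, and put $n_i=m_i-s$. Let $Z_{s,\alpha,\beta}$ be the closure of the locus of bundles
$$V_+\oplus\mathcal O^s\oplus V_-,$$
where $V_+,V_-$ are semistable of ranks $\alpha,\beta$ and degrees $n_0,-n_1$. It is irreducible. Stacks of bundles on $B$ have dimension zero, so counting automorphisms gives
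$$\operatorname{codim}Z_{s,\alpha,\beta}=s^2+sn_0+sn_1+n_0\beta+n_1\alpha=m_0m_1-n_0n_1+n_0\beta+n_1\alpha. \tag{6}$$

Put $s_0=\min(m_0,m_1)$. If $s_0<k$ or $m_0=m_1=k$, let $Z_{\rm cl}$ be the closure of the locus of bundles $\mathcal O^{s_0}\oplus V$, with $V$ general of rank $k-s_0$ and degree $e$. The same count shows that it has codimension $m_0m_1$.

**Proposition 9.** *The components of $\mathcal B^r$ are $Z_{\rm cl}$, when it is defined, and the $Z_{s,\alpha,\beta}$ satisfying (1).*

*Proof.* Let $E$ be a general point of a component. We first show that $h^0(E)=m_0$. If not, choose $E'\subset E$ of colength one with $h^0(E')=h^0(E)-1$. The bundles containing $E'$ with colength one form an irreducible family in $\mathcal B^r$ through $E$. Since $h^1(E')>0$, its general member has only $h^0(E')$ sections, a contradiction.

Write $E=V_+\oplus V_0\oplus V_-$ according to the sign of the slopes, and put $s=h^0(V_0)$. Atiyah's indecomposable unipotent bundle of rank $l$ is a limit of sums of $\mathcal O$ and $l-1$ line bundles of degree zero. (Under the Fourier–Mukai transform, this is the collision of $l-1$ points with the origin.) So $V_0$ is a limit of bundles $\mathcal O^s\oplus V'$ with $\deg V'=0$.

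Absorb $V'$ into $V_+$ if $V_+\neq 0$, and into $V_-$ otherwise. Then deform $V_+$ and $V_-$ to general bundles. This shows that the component is some $Z_{s,\alpha,\beta}$ or $Z_{\rm cl}$. As $\mathcal B^r$ is determinantal, its components have codimension at most $m_0m_1$. By (6), this is the last inequality of (1).

Conversely, at a bundle $E$ with $h^0(E)=m_0$, the tangent space to $\mathcal B^r$ has codimension equal to the rank of the Petri map
$$H^0(E)\otimes H^0(E^\vee)\to\operatorname{End}E .$$
It suffices to show that this rank equals $\operatorname{codim}Z$ at a general point of each listed $Z$. The blocks involving the trivial summand are injective. This settles $Z_{\rm cl}$.

For $Z_{s,\alpha,\beta}$ it remains to show that
$$H^0(V_+)\otimes H^0(V_-^\vee)\to H^0(V_+\otimes V_-^\vee)$$
is surjective, since its target has dimension $n_0\beta+n_1\alpha$.

By (1), $V_+$ has slope greater than $1$, so it is globally generated. Let $U$ be the kernel of its evaluation map. Up to a shift, $U$ is the image of $V_+$ under the spherical twist by $\mathcal O$, which is an autoequivalence [ST]. So indecomposable summands go to indecomposable bundles, and $U$ is semistable of slope $-n_0/(n_0-\alpha)$.

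By (1), the semistable bundle $U\otimes V_-^\vee$ has nonnegative slope. Its $H^1$ therefore vanishes after a general degree zero twist of $V_-$. This gives the surjectivity. ∎

### 5.3. Proof of Theorem B

The components with $s=0$ satisfy $JZ=Z$. The others are not invariant under twisting, because a general twist of their general member has fewer than $m_0$ sections. For them $\operatorname{codim}JZ=\operatorname{codim}Z-1$. If $g\ge4k^3$, Theorem B now follows from Theorem A, Proposition 9 and (6).

Now let $B$ be general and $g\ge2$. By Lemma 1 and Proposition 8, over a dense open subset of $\mathcal H$, the map $\Phi$ is smooth wherever $f_*L$ is not semistable. Proposition 7 holds for all $g$. So the arguments of §4 apply to every closed substack of the non-semistable locus.

This proves the statement on Harder–Narasimhan strata. It also covers all intersections of distinct components of $\mathcal B^r$, and every component except $Z_{\rm cl}$ when $m_0=m_1$.

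In that last case $e=0$. For a semistable bundle $E$ of degree zero, $H^0(E)\otimes\mathcal O$ is a subbundle of $E$, so the Petri map is injective. Hence the semistable bundles with $h^0=i$ form a smooth substack of codimension $i^2$. Its conormal vectors are endomorphisms factoring through a trivial bundle. By Proposition 8, $\Phi$ is transverse to this substack over a dense open subset of $\mathcal H$.

The non-semistable part of $Z_{\rm cl}$ has codimension greater than $m_0^2$, and so does its preimage for general $f$. Every component of $W^{Z_{\rm cl}}(f)$ has codimension at most $m_0^2$, because $\mathrm{Bun}$ is smooth. So each such component has dimension exactly $\rho$, and its general point has semistable direct image. It is therefore contained in no other $W^Z(f)$, and is a component of $W^r_d(C)$. Finally, Proposition 7 shows that $W^{Z_{\rm cl}}(f)$ is nonempty when $\rho\ge0$. ∎
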